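\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\title{Convergence to Equilibrium and the Energy Criterion for Rotating Self-Gravitating Viscous Liquids}
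\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the free boundary Navier--Stokes equations for a rotating, self-gravitating, incompressible liquid without surface tension. We prove the energy criterion of Thomson and Tait with no hypothesis on the second variation: at given volume and angular momentum, a figure of equilibrium is nonlinearly stable if and only if it is a local minimizer of the energy. A slightly perturbed motion whose shape stays close in measure to a figure of equilibrium remains regular and converges to a single figure. As applications, we prove the stability of the Maclaurin spheroid at the Jacobi bifurcation, the passage from Maclaurin spheroids to Jacobi ellipsoids just beyond it, and tidal locking near wide liquid binaries. The proof combines a \L ojasiewicz--Simon inequality, uniform in the conserved quantities, with a linear estimate that is summable in time although there is no spectral gap.\\[1mm]
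\textbf{Keywords}: figures of equilibrium, free boundary Navier--Stokes equations, secular stability, \L ojasiewicz--Simon inequality, convergence to equilibrium.
\end{abstract}

\section{Introduction}

An isolated mass of viscous liquid that moves under its own gravitation and fills a region $\Omega(t)\subset\R^3$ obeys the equations
\begin{equation}\label{ns1}
v_t+v\cdot\nabla v=\Div \T(v,p)+\nabla U_{\Omega(t)},\qquad \Div v=0\qquad\text{in }\Omega(t),
\end{equation}
with the free boundary conditions
\begin{equation}\label{ns2}
\T(v,p)n=0,\qquad V_n=v\cdot n\qquad\text{on }\partial\Omega(t),
\end{equation}
and the initial conditions
\begin{equation}\label{ns3}
\Omega(0)=\Omega_0,\qquad v(0)=v_0 .
\end{equation}
Here $\T(v,p)=2\nu Dv-p\,\mathrm{Id}$, $Dv$ is the symmetric gradient, $\nu>0$ is the viscosity, $n$ is the outward normal, $V_n$ is the normal velocity of the boundary, and $U_\Omega(x)=\int_\Omega|x-y|^{-1}dy$. The density and the gravitational constant equal $1$.

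The momentum, the angular momentum and the volume of each component are conserved. In a suitable inertial frame,
\begin{equation}\label{norm}
\int_{\Omega(t)}x\,dx=0,\qquad \int_{\Omega(t)}v\,dx=0,\qquad \int_{\Omega(t)}x\times v\,dx=Le_3 .
\end{equation}
The energy decreases:
\begin{equation}\label{energy}
E=\frac12\int_{\Omega(t)}\big(|v|^2-U_{\Omega(t)}\big)dx,\qquad \frac{dE}{dt}=-2\nu\int_{\Omega(t)}|Dv|^2dx .
\end{equation}
Write $x'=(x_1,x_2,0)$. For a set $\Omega$ with barycenter $b$ put
\begin{gather*}
I(\Omega)=\int_\Omega|x'-b'|^2dx,\qquad W_L(\Omega)=\frac{L^2}{2I(\Omega)}-\frac12\int_\Omega U_\Omega\,dx,\\
\Phi_{\Omega,L}(x)=U_\Omega(x)+\frac{L^2}{2I(\Omega)^2}|x'-b'|^2 .
\end{gather*}
A set $F$ with barycenter $0$ is a \emph{figure of equilibrium} with angular momentum $L$ if $\Phi_{F,L}$ is constant on the boundary of each component. It then rotates rigidly about the $x_3$-axis with angular velocity $L/I(F)$. The best known figures are the Maclaurin spheroids and the Jacobi ellipsoids. The second family branches off from the first at the eccentricity $0.8127\ldots$; see \cite{Ch,Ly}.

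Thomson and Tait \cite{TT} asserted that, in the presence of any viscosity, the stable figures are exactly those of minimal energy at given angular momentum. A spheroid flatter than the critical one should therefore turn into a Jacobi ellipsoid. Poincar\'e \cite{Po} and Lyapunov \cite{Lia} built the theory of secular stability on this principle. Their arguments take the existence of the perturbed motion for all time for granted. They also cannot exclude thin protuberances of the surface, since the energy controls the shape only in an integral sense.

The rigorous theory of \eqref{ns1}--\eqref{ns3} is due to Solonnikov. He proved stability when the second variation of the energy is positive, first with surface tension \cite{So1} and then without it \cite{So2}. He also proved instability of axisymmetric figures when the second variation takes negative values; see \cite{So3} and also \cite{So4}. For compressible viscous stars, Cheng, Lin and Wang \cite{CLW} recently obtained global stability of slowly rotating polytropes under axisymmetric perturbations, again with a coercive second variation. The viscous instability of Maclaurin spheroids was computed in \cite{RS}, and their evolution towards Jacobi ellipsoids was followed numerically in an ellipsoidal model in \cite{PT}. For the synchronization of binaries by tidal friction we refer to the energy analysis in \cite{Hut} and to the viscoelastic satellite model in \cite{BH}.

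These works leave two questions open. Is the energy criterion true when the second variation degenerates, as it does at the critical spheroid? Where does the liquid go after it leaves an unstable figure? We answer the first question in general, and the second one near the Jacobi bifurcation.

We fix a figure of equilibrium $F$ with boundary $\Gamma$, angular momentum $L_0$, angular velocity $\omega_0=L_0/I(F)$ and energy $E_*=W_{L_0}(F)$. We assume:

\smallskip
\noindent(\textbf{H1}) $F$ is bounded and $\Gamma$ is $C^\infty$. The components $F_1,\dots,F_N$ have disjoint closures and connected boundaries $\Gamma_1,\dots,\Gamma_N$.

\noindent(\textbf{H2}) $0<\omega_0<\sqrt{2\pi}$.

\noindent(\textbf{H3}) No two components are bodies of revolution about the same line.

\begin{remark}
The upper bound in (H2) is Poincar\'e's. Since $\Delta\Phi_{F,L_0}=2\omega_0^2-4\pi<0$ in $F$, Hopf's lemma shows that the effective gravity
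\[
a:=-\partial_n\Phi_{F,L_0}
\]
is positive on $\Gamma$. Assumption (H3) is void for a single body. It excludes, for instance, a planet with a coaxial ring, which can rotate at different rates without friction.
\end{remark}

In Section 2 we define spaces $H^1_*$ and $H^2_*$ of functions on $F$ with
\[
H^4(F)\subset H^1_*\subset C(\overline F),\qquad H^5(F)\subset H^2_*\subset C^1(\overline F),\qquad H^2_*|_\Gamma\subset C^3(\Gamma).
\]
By \emph{data} we mean a domain $\Omega_0=X_0(F)$ and a divergence free field $v_0$ satisfying \eqref{norm} for some $L$. Their \emph{size} is
\[
\eps=\|X_0-\id\|_{H^2_*}+\|v_0\circ X_0-\omega_0e_3\times \id\|_{H^1_*}.
\]
The data are \emph{constrained} if $L=L_0$ and $|X_0(F_i)|=|F_i|$ for all $i$. No symmetry is assumed.

Let $R_\vartheta$ be the rotation by the angle $\vartheta$ about the $x_3$-axis, and put
\[
d(\Omega)=\min_\vartheta|R_\vartheta\Omega\,\triangle\,F| .
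\]
We describe a solution in the frame that rotates with $\omega(t)=L/I(\Omega(t))$. Thus $\vartheta(t)=\int_0^t\omega$, the particle with label $y\in F$ is at $R_{\vartheta(t)}X(t,y)$, $X(0)=X_0$, and
\begin{equation}\label{frame}
\Omega(t)=R_{\vartheta}X(t,F),\qquad v(t,R_\vartheta X)=R_\vartheta(\omega e_3\times X+u),\qquad u=X_t .
\end{equation}
We measure the solution by
\[
\mathcal N(T)=\sup_{0\le t<T}\big(\|X(t)-\id\|_{H^2_*}+\|u(t)\|_{H^1_*}\big)+\int_0^T\|u(t)\|_{H^2_*}dt .
\]
Constants $C,c$ depend only on $F$ and $\nu$. Our first result needs no minimality of $F$.

\begin{theorem}\label{T1}
Assume (H1)--(H3). There is $\rho_0>0$ with the following property. Let $0<\rho\le\rho_0$ and let the data have size $\eps\le\rho$. Then, for some $T\in\mathbb N\cup\{\infty\}$, problem \eqref{ns1}--\eqref{ns3} has a unique solution up to time $T$, it satisfies $\mathcal N(T)\le C\rho^{1/2}$, and one of the following holds.

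\noindent (a) $T<\infty$, and $d(\Omega(t))>\rho$ for some $t\le T$.

\noindent (b) $T=\infty$, $d(\Omega(t))\le\rho$ for all $t$, and there is $X_\infty$ such that
\[
\lim_{t\to\infty}\big(\|X(t)-X_\infty\|_{H^2_*}+\|u(t)\|_{H^1_*}\big)=0 .
\]
The set $F_\infty=X_\infty(F)$ is a figure of equilibrium with angular momentum $L$, and $\omega(t)\to L/I(F_\infty)$.
\end{theorem}

In case (b) we say that the solution \emph{converges to} $F_\infty$. We call $F$ a \emph{local energy minimizer} if all constrained data of sufficiently small size have energy at least $E_*$. We call $F$ a \emph{strict minimizer} if $W_{L_0}(\Omega)\ge W_{L_0}(F)$ whenever $\partial\Omega$ is an $H^3$-small normal graph over $\Gamma$ enclosing the same volumes, with equality only if $\Omega$ is a translate of some $R_\vartheta F$.

\begin{theorem}[Energy criterion]\label{T2}
Assume (H1)--(H3).

\noindent (i) If $F$ is a local energy minimizer, there is $\theta\in(0,\frac12]$ such that all constrained data of small size $\eps$ give global solutions with $\mathcal N(\infty)\le C\eps^\theta$. Each of them converges to a figure of equilibrium.

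\noindent (ii) If $F$ is not a local energy minimizer, there are constrained data of arbitrarily small size for which $d(\Omega(t))>\rho_0$ at some time $t$.

\noindent (iii) If $F$ is a strict minimizer, then for each small $\rho>0$ alternative (b) of Theorem \ref{T1} holds for all data of sufficiently small size, constrained or not.
\end{theorem}

Fix a volume. Let $\mathcal M_L$ be the Maclaurin spheroid of this volume with angular momentum $L$, let $L_*$ be the bifurcation value, and let $\mathcal J_L$, $L>L_*$, be the Jacobi ellipsoid.

\begin{theorem}[From Maclaurin to Jacobi]\label{T3}
Let $F=\mathcal M_{L_*}$. All data of the same volume and of sufficiently small size give global solutions, and $\mathcal N(\infty)\to0$ as the size tends to $0$.

If $L\le L_*$, the solution converges to $\mathcal M_L$. If $L>L_*$, it converges to $\mathcal M_L$ or to a rotated copy of $\mathcal J_L$. The limit is the Jacobi ellipsoid whenever $E(0)<W_L(\mathcal M_L)$. For each $L>L_*$ close to $L_*$, such data exist arbitrarily close, in $C^\infty$, to the rigid rotation of $\mathcal M_L$.
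\end{theorem}

\begin{theorem}[Tidal locking]\label{T4}
Let $m_1,m_2>0$. For every sufficiently large $L_0$ there is a figure of equilibrium with two nearly spherical components of volumes $m_1,m_2$ such that all data of sufficiently small size give global solutions that converge to a figure of equilibrium. In particular, the orbit becomes circular, and both spins become aligned and synchronous with it.
\end{theorem}

Let us indicate where the tools come from. Simon \cite{Si} extended the gradient inequality of \L ojasiewicz \cite{Lo} to infinite dimensions by a Lyapunov--Schmidt reduction. For analytic gradient systems in finite dimensions, the equivalence of stability and local minimality is proved in \cite{AK}. Length bounds that are uniform in a parameter go back to Kurdyka \cite{Ku} and to D'Acunto and Kurdyka \cite{DK}. The control of a Lagrangian map by maximal $L^1$-regularity in real interpolation spaces was developed in \cite{DHMT}. The frame \eqref{frame}, conormal derivatives and estimates on separate frequency bands are also used in \cite{CLW}.

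Simon's method does not apply directly to \eqref{ns1}--\eqref{ns3}, for three reasons. First, the free surface is not smoothed. A ripple of wave number $k$ relaxes at a rate of order $1/k$, so there is neither a spectral gap nor compactness of orbits. The usual remedy \cite{GT} balances growth of high norms against fast decay of low norms. This is the second obstacle: near a degenerate figure the decay may be slow, and in Theorem \ref{T3} the solution may wait near $\mathcal M_L$ for an arbitrarily long time. Third, the dissipation does not see rigid motions of the components.

We proceed as follows. Let $\Sigma$ be the sum, over unit time intervals, of the highest norms of the velocity and of the surface potential. We show by a linear estimate that $\Sigma$ is bounded by the data and by the sum of the square roots of the energy dissipated in these intervals. The \L ojasiewicz--Simon inequality in the \emph{strong} norm bounds the latter sum by $\Sigma^{1/2}$ times a small factor. The two bounds together control $\Sigma$, and no decay rate is needed. This absorption is modelled on the convergence proofs for discrete descent methods in \cite{AB}.

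Section 2 contains the function spaces and the equations in the rotating frame. Section 3 treats the stationary problem, and Section 4 the \L ojasiewicz--Simon inequality. The linear estimate is proved in Section 5, and the four theorems in Section 6.

\section{Preliminaries}

Fix finitely many smooth vector fields $Z_1,Z_2,\dots$ on $\overline F$ that are tangent to $\Gamma$ and generate all such fields over $C^\infty(\overline F)$. For $k\in\{-1,0,1,2\}$ and integers $m\ge0$ let
\[
H^k_m=\{f:\ Z^\alpha f\in H^k(F)\text{ for every product $Z^\alpha$ of at most $m$ of these fields}\},
\]
where $H^{-1}(F)$ is the dual of $H^1_0(F)$. Commuting derivatives, one sees that $\nabla:H^{k}_m\to H^{k-1}_m$ is bounded and that $H^2_m\subset H^1_{m+1}$. For $k\ge1$ the trace maps $H^k_m$ to $H^{k+m-1/2}(\Gamma)$.

We give $L^2(\Gamma)$ the inner product $\langle f,g\rangle=\int_\Gamma fg\,a^{-1}dS$. Let $P$ be the orthogonal projection onto the complement of the locally constant functions, and put $\mathring H^s=PH^s(\Gamma)$. Write $L^2_tB$ and $H^s_tB$ for $B$-valued spaces on the time interval $(0,1)$. Define
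\begin{align*}
\mathbb U_m&=L^2_tH^2_m\cap H^1_tH^0_m, &
\mathbb H_m&=L^2_tH^{m+1/2}(\Gamma)\cap H^{1/4}_tH^m(\Gamma),\\
\mathbb Q_m&=\{q\in L^2_tH^1_m:\ q|_\Gamma\in\mathbb H_m\}, &
\mathbb D_m&=L^2_tH^0_m\times(L^2_tH^1_m\cap H^1_tH^{-1}_m)\times\mathbb H_m,\\
\mathbb K_m&=L^2_t\mathring H^{m+3/2}, &
\mathbb S_m&=\{\phi:\ \phi(0)\in\mathring H^{m+1/2},\ \phi_t\in\mathbb K_m\},
\end{align*}
and
\[
\XX_m=H^1_tH^2_m,\qquad \EE_m=\mathbb U_m\times\mathbb Q_m\times\mathbb S_m,\qquad \FF_m=\mathbb D_m\times\mathbb K_m .
\]
By the usual trace theorems, $\mathbb U_m\subset C([0,1];H^1_m)$, and $\nabla u|_\Gamma\in\mathbb H_m$ for $u\in\mathbb U_m$.

For any of these scales $B_m$ let $B_*=(B_2,B_3)_{1/2,1}$ be the real interpolation space \cite{BL}, with the norm
\begin{equation}\label{star}
\|f\|_*=\inf\Big\{\sum_j\|f_j\|_{B_2}^{1/2}\|f_j\|_{B_3}^{1/2}:\ f=\sum_jf_j\Big\}.
\end{equation}
This defines $H^1_*$ and $H^2_*$. We drop the star from $\EE,\FF,\XX,\mathbb D,\mathbb K,\mathbb S$. On $\Gamma$, the scales $H^{m+1/2}$ and $H^{m+3/2}$ give the Besov spaces $B^3:=B^3_{2,1}(\Gamma)\subset H^3(\Gamma)$ and $B^4:=B^4_{2,1}(\Gamma)\subset C^3(\Gamma)$.

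By \eqref{star}, a multilinear map with norms $M_2,M_3$ at the levels $2,3$ has norm at most $(M_2M_3)^{1/2}$ at level $*$. Applied to Taylor coefficients, this shows that \emph{a map which is analytic near a point at both levels $2$ and $3$ is analytic near that point at level $*$}. It also follows from \eqref{star} that, for $Y=(u,q,\phi)\in\EE$,
\begin{equation}\label{emb}
\sup_t\big(\|u\|_{H^1_*}+\|\phi\|_{H^3(\Gamma)}\big)+\int_0^1\|u\|_{H^2_*}dt+\|u\|_{L^2_tH^4(\Gamma)}+\|\phi_t\|_{L^2_tH^4(\Gamma)}\le C\|Y\|_{\EE}.
\end{equation}

\begin{lemma}\label{Lprod}
For $m\ge1$, $H^1_m\subset C(\overline F)$ is an algebra, and $H^1_m\cdot H^0_m\subset H^0_m$.
\end{lemma}

\begin{proof}
Near $\Gamma$ use tangential and normal coordinates $(\tau,\mathsf n)$. The trace and Sobolev theorems give
\[
H^1_0\subset L^\infty_{\mathsf n}H^{1/2}_\tau\subset L^\infty_{\mathsf n}L^4_\tau,\qquad H^1_1\subset C_{\mathsf n}H^{3/2}_\tau\subset C^0,\qquad H^0_1\subset L^2_{\mathsf n}L^4_\tau,
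\]
where the lower index of $H$ is the level $m$. Let $f\in H^1_m$, $g\in H^0_m$ and $|\alpha|+|\beta|\le m$. Then $Z^\alpha f\,Z^\beta g\in L^2$, by the second inclusion if $|\alpha|<m$ and by the other two if $|\alpha|=m$. In the interior, use $H^2\subset C^0$ and $H^1\subset L^4$. The algebra property follows from $\nabla(fg)=f\nabla g+g\nabla f$.
\end{proof}

For a map $X$ close to the identity put
\[
j_X=\det\nabla X,\qquad \adj\nabla X=j_X(\nabla X)^{-1},\qquad N_X=(\adj\nabla X)^Tn .
\]
The vector $N_X\,dS$ is the pull-back of $n\,dS$, and it involves only tangential derivatives of $X|_\Gamma$. Let
\[
S_X\sigma(y)=\int_\Gamma\frac{\sigma(z)}{|X(y)-X(z)|}\,dS_z,\qquad S=S_{\id}.
\]
By the divergence theorem, on $\Gamma$ we have
\begin{equation}\label{pot}
(\nabla U_{X(F)})\circ X=-S_XN_X,\qquad 2\,U_{X(F)}\circ X=S_X(X\cdot N_X)-X\cdot S_XN_X .
\end{equation}

\begin{lemma}\label{Lsingle}
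Let $s\ge3$. Near the identity, $X\mapsto S_X$ is an analytic map from $H^s(\Gamma)$ to the bounded operators $H^{s-1}(\Gamma)\to H^s(\Gamma)$. Hence both expressions in \eqref{pot} are analytic from $H^s(\Gamma)$ to $H^s(\Gamma)$.
\end{lemma}

\begin{proof}
Extend $X-\id$ linearly to an element of $H^{s+1/2}(\R^3)$ supported in a fixed ball. Then $X$ is a diffeomorphism of $\R^3$, and the matrix
\[
M=j_X(\nabla X)^{-1}(\nabla X)^{-T}-\mathrm{Id}\in H^{s-1/2}(\R^3)
\]
is small and analytic in $X$. The function $w=S_X\sigma$, now defined on $\R^3$, vanishes at infinity and solves $-\Div((\mathrm{Id}+M)\nabla w)=4\pi\sigma\delta_\Gamma$. Therefore
\[
\nabla w=\nabla S\sigma-\nabla\Delta^{-1}\Div(M\nabla w).
\]
By elliptic regularity for the transmission problem across the smooth surface $\Gamma$, the operator $\nabla S$ maps $H^{s-1}(\Gamma)$ to the algebra $H^{s-1/2}(\R^3\setminus\Gamma)$, and $\nabla\Delta^{-1}\Div$ is bounded on this algebra. The latter operator is also bounded on $L^2(\R^3)$, so the equation has only one solution in $L^2$. This solution is given by a Neumann series in the algebra. Taking the trace of $w$ finishes the proof.
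\end{proof}

Let $\Delta_D$ be the Dirichlet Laplacian of $F$. The projection $Q=1-\nabla\Delta_D^{-1}\Div$ is bounded on each $H^1_m$. Put
\[
\cS(u,q)=\big(u_t-\Div\T(u,q),\ \Div u,\ \T(u,q)n|_\Gamma\big).
\]

\begin{lemma}\label{Lstokes}
For all $m\ge0$ and for $m=*$, the map $(u,q)\mapsto(\cS(u,q),Qu(0))$ is an isomorphism from $\mathbb U_m\times\mathbb Q_m$ onto $\mathbb D_m\times QH^1_m$.
\end{lemma}

\begin{proof}
We use the maximal $L^2$-regularity of the Stokes system with traction boundary condition \cite{SS}, \cite[Chapter 7]{PS}. It states that for $(f,g,h)\in\mathbb D_0$ and $u_0\in H^1(F)$ with $\Div u_0=g(0)$ there is a unique $(u,q)\in\mathbb U_0\times\mathbb Q_0$ with $\cS(u,q)=(f,g,h)$ and $u(0)=u_0$, and that it depends boundedly on the data. Since $u_0=Qu_0+\nabla\Delta_D^{-1}g(0)$, this is the case $m=0$.

Suppose that the lemma holds at level $m$, and take data of level $m+1$. Then $u(0)\in H^1_{m+1}$. Let $\chi_\tau$ be the flow of one of the fields $Z_i$. The pair $(u,q)\circ\chi_\tau$ solves a system $\cS_\tau$ with data $(f,g,h)\circ\chi_\tau$. The difference $\cS_\tau-\cS$ consists of spatial derivatives of the same orders as in $\cS$, with smooth coefficients of size $O(\tau)$. It is therefore $O(\tau)$ as a map from $\mathbb U_m\times\mathbb Q_m$ to $\mathbb D_m$. So the difference quotients of $(u,q)$ along $\chi_\tau$ are bounded at level $m$, which gives level $m+1$. Level $*$ follows by interpolation.
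\end{proof}

We now write the problem in the frame \eqref{frame}. A subscript $X$ on $\nabla,\Div,D,\T$ denotes the pull-back by $X$. Let $\cH$ be the harmonic extension from $\Gamma$ to $F$, and put
\[
\omega_X=\frac{L}{\int_F|X'|^2j_X},\qquad
\dot\omega_X=-2\omega_X\frac{\int_FX'\cdot u\,j_X}{\int_F|X'|^2j_X},\qquad
\Phi_X=U_{X(F)}+\frac12\omega_X^2|x'|^2 .
\]
For given $X$ and $L$ we define two operators that are \emph{linear} in $Y=(u,q,\phi)$:
\[
\cL_XY=\begin{pmatrix}
u_t+2\omega_Xe_3\times u+\dot\omega_Xe_3\times X-\Div_X\T_X(u,q)-\nabla_X\cH\phi\\[1mm]
\Div\big((\adj\nabla X)u\big)\\[1mm]
\T_X(u,q)N_X\\[1mm]
\phi_t-P\big[u\cdot(\nabla\Phi_X)\circ X+S_X(u\cdot N_X)+\omega_X\dot\omega_X|X'|^2\big]
\end{pmatrix}
\]
and, with $\mathsf m=\int_FX\times u\,j_X$,
\[
\cO_XY=\Big(D_Xu,\ \int_Fu\,j_X,\ e_3\cdot\mathsf m,\ \int_\Gamma\phi\,X\times N_X\,dS-\omega_Xe_3\times\mathsf m\Big).
\]
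The norm of $\cO_XY$ is taken in $L^2_t(L^2(F)\times\R^7)$. We write $\cL$ and $\cO$ when $X=\id$ and $L=L_0$.

By a \emph{solution} of \eqref{ns1}--\eqref{ns3} we mean a solution of
\begin{equation}\label{sys}
\cL_XY=0,\qquad X_t=u,
\end{equation}
with the initial values
\begin{equation}\label{init}
X(0)=X_0,\qquad u(0)=v_0\circ X_0-\omega_{X_0}e_3\times X_0,\qquad \phi(0)=P(\Phi_{X_0}\circ X_0).
\end{equation}
We require that $X,u,\phi$ be continuous in time and that the pieces $Y_k=Y(k+\cdot)|_{(0,1)}$ belong to $\EE$. The pieces $X_{(k)}$ of $X$ are defined in the same way. Part (ii) of the next lemma justifies this definition.

\begin{lemma}\label{Lform}
(i) Near $(\id,L_0)$, the operators $\cL_X:\EE\to\FF$ and $\cO_X$ are Lipschitz functions of $(X,L)\in\XX\times\R$ in the operator norm. Moreover $\|\phi(0)\|_{B^4}\le C(\|X_0-\id\|_{H^2_*}+|L-L_0|)$.

\noindent (ii) Problem \eqref{sys}--\eqref{init} is equivalent to \eqref{ns1}--\eqref{ns3}. Along a solution,
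\begin{equation}\label{ids}
\phi=P(\Phi_{X(F),L}\circ X),\qquad \cO_XY=(D_Xu,0,0,0),\qquad E=W_L(X(F))+\frac12\int_F|u|^2j_X .
\end{equation}
\end{lemma}

\begin{proof}
(i) It suffices to prove analyticity at the levels $m=2,3$. By Lemma \ref{Lprod}, $H^1_tH^1_m$ is an algebra. It contains $\nabla X$ and its inverse, and it multiplies $L^2_tH^0_m$, $L^2_tH^1_m$ and $H^1_tH^0_m$. This settles the first row of $\cL_X$. It also settles the second row, because $\Div((\adj\nabla X)u)=\tr((\adj\nabla X)\nabla u)$ by the Piola identity. The traces of the coefficients lie in $H^1_tH^{m+1/2}(\Gamma)$, which multiplies $\mathbb H_m$. This settles the third row. The fourth row and the bound on $\phi(0)$ follow from Lemma \ref{Lsingle} with $s=m+\frac32$, since $P\Phi_{F,L_0}=0$. The claim for $\cO_X$ is clear.

(ii) Let \eqref{sys}--\eqref{init} hold. The second row says that $j_X$ does not depend on $t$. Hence $\dot\omega_X=\frac{d}{dt}\omega_X$, and the bracket in the fourth row is $\partial_t(\Phi_X\circ X)$. Thus $\phi=P(\Phi_X\circ X)$, that is, $\phi=\Phi_X\circ X-c_i(t)$ on $\Gamma_i$. Define the pressure in the rotating frame by
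\[
q=(p-\Phi_X)\circ X+c_i+\cH\phi\qquad\text{in }F_i .
\]
Then $q=p\circ X$ on $\Gamma$. With $\dot\vartheta=\omega=\omega_X$, the acceleration of a particle is
\[
R_\vartheta\big(u_t+2\omega e_3\times u+\dot\omega e_3\times X-\omega^2X'\big).
\]
So the first three rows are \eqref{ns1}--\eqref{ns2}. These steps can be reversed.

The conservation laws now give \eqref{norm} and \eqref{energy} for all $t$. In particular $\Omega=X(F)$ has barycenter $0$, so that $\Phi_X=\Phi_{\Omega,L}$ and $\int u\,j_X=0$. Conservation of angular momentum reads
\[
\mathsf m=Le_3-\omega\int_\Omega(|x|^2e_3-x_3x)\,dx .
\]
Hence $e_3\cdot\mathsf m=0$, which gives the formula for $E$, and $e_3\times\mathsf m=\omega\int_\Omega x_3\,e_3\times x$. Finally, $\int_\Omega x\times\nabla U_\Omega=0$, and so
\[
\int_\Gamma\phi\,X\times N_X\,dS=\int_\Omega x\times\nabla\Phi_X\,dx=\omega^2\int_\Omega x_3\,e_3\times x\,dx=\omega e_3\times\mathsf m .\qedhere
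\]
\end{proof}

\section{Stationary Problem}

A domain near $F$ is bounded by a normal graph $\{y+\eta(y)n(y):y\in\Gamma\}$. We label it $F_\zeta$, where
\[
\zeta(y)=\int_0^{\eta(y)}\det(\mathrm{Id}+s\,dn(y))\,ds .
\]
The map $\eta\mapsto\zeta$ is an analytic diffeomorphism near $0$ in $H^3(\Gamma)$. The volume of the $i$-th component of $F_\zeta$ is $|F_i|+\int_{\Gamma_i}\zeta$, and $|F_\zeta\triangle F|=\|\zeta\|_{L^1}$. In this section and the next, gradients and orthogonality refer to the unweighted space $L^2(\Gamma,dS)$.

\begin{lemma}\label{Lgrad}
The function $W_L(F_\zeta)$ is analytic in $(\zeta,L)\in H^3(\Gamma)\times\R$ near $(0,L_0)$. Its gradient in $\zeta$ is
\[
G(\zeta,L)=-\Phi_{F_\zeta,L}\circ(\id+\eta n),
\]
which is analytic with values in $H^3(\Gamma)$. Moreover, $D_\zeta G(0,L_0)=a-S+\mathcal K$, where $\mathcal K$ has finite rank and vanishes on all $\zeta$ orthogonal to $1,y_1,y_2,|y'|^2$.
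\end{lemma}

\begin{proof}
The formula for $G$ follows by differentiating the integrals in $W_L$. Lemma \ref{Lsingle} shows that $G$ is analytic, and hence so is $W_L$. When we differentiate $G$, the motion of the point of evaluation gives $a$, and the variation of $U$ gives $-S$. The variations of $I$ and $b'$ give $\mathcal K$.
\end{proof}

Since $a>0$ and $S$ is compact, the Hessian is a Fredholm operator of index zero on $H^3(\Gamma)$. It can be coercive only in $L^2$, and the next lemma shows that this suffices.

\begin{lemma}\label{Lconv}
Let $\mathcal W(\sigma,\zeta)$ be a function of a parameter $\sigma\in\R^k$ and of $\zeta\in H^3(\Gamma)$, whose gradient in $\zeta$ is of class $C^1$ with values in $H^3(\Gamma)$. Suppose that its Hessian in $\zeta$ at $(\sigma_0,0)$ is $L^2$-coercive on a subspace. Then, for $\sigma$ near $\sigma_0$, $\mathcal W(\sigma,\cdot)$ is strictly convex on a fixed $H^3$-ball of that subspace.
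\end{lemma}

\begin{proof}
A symmetric operator that is bounded on $H^3$ is bounded on $H^{-3}$ by duality, and on $L^2$ by interpolation, with a comparable bound. Applied to differences of Hessians, this shows that the Hessian is continuous in the operator norm of $L^2$.
\end{proof}

Let now $F=\mathcal M_{L_*}$, for which $\omega_0^2\approx0.374\,\pi$, and let
\[
\cP=\mathrm{span}\{1,\ y_1,\ y_2,\ y_3,\ y_1^2,\ y_2^2,\ y_1y_2\}\subset L^2(\Gamma).
\]
By the equation of $\Gamma$, this space also contains $y_3^2$. We use two classical facts \cite{Po,Lia,Ly}.

\smallskip
\noindent(\textbf{C1}) $\int_\Gamma(a\zeta-S\zeta)\zeta\,dS>0$ for every nonzero $\zeta\in\cP^\perp$. In other words, at the critical spheroid, Poincar\'e's coefficients of stability are positive for the harmonics $y_1y_3$, $y_2y_3$ and for all harmonics of degree at least $3$.

\noindent(\textbf{C2}) Consider the centered ellipsoids of the given volume with a vertical principal axis. The figures of equilibrium among them with angular momentum $L$ are $\mathcal M_L$ and, for $L>L_*$, the rotated copies of $\mathcal J_L$. In this class, $\mathcal M_L$ is the only minimizer of $W_L$ if $L\le L_*$, and it is not a local minimizer if $L>L_*$.

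\begin{lemma}\label{Lmac}
The spheroid $F=\mathcal M_{L_*}$ is a strict minimizer. Every figure of equilibrium that is $H^3$-close to $F$, with $L$ close to $L_*$, is an ellipsoid with a vertical principal axis.
\end{lemma}

\begin{proof}
Let $A$ range over the four-dimensional space of symmetric matrices that have $e_3$ as an eigenvector. We claim that every $\Omega$ that is $H^3$-close to $F$ has the form $b+AF_\zeta$, with $(b,A)$ near $(0,\mathrm{Id})$ and $\zeta\in\cP^\perp$ small in $H^3$.

Extend each $p\in\cP$ to a smooth function $\hat p$ that is constant along the normals near $\Gamma$. The condition $\zeta\perp\cP$ then reads
\[
\int_{A^{-1}(\Omega-b)}\hat p\,dx=\int_F\hat p\,dx\qquad\text{for all }p\in\cP .
\]
These are seven equations, smooth in $(b,A)$. At the base point their derivative is $-\int_\Gamma p\,(\dot b+\dot Ay)\cdot n\,dS$. If $\Gamma=\{y\cdot By=1\}$, then $n=By/|By|$, and $(\dot b,\dot A)\mapsto(\dot b+\dot Ay)\cdot By$ is a bijection onto $\cP$. So the derivative is invertible, and the implicit function theorem proves the claim.

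The gradient of $\zeta\mapsto W_L(AF_\zeta)$ is $-\det A\;\Phi_{AF_\zeta,L}\circ A(\id+\eta n)$. It is analytic by Lemma \ref{Lsingle}. At $\zeta=0$ it belongs to $\cP$, because the interior potential of the ellipsoid $AF$ is a quadratic polynomial that is even in $x_3$. So $\zeta=0$ is a critical point on $\cP^\perp$ for all $A$ and $L$.

At $(A,L)=(\mathrm{Id},L_*)$ the Hessian is coercive on $\cP^\perp$, by Lemma \ref{Lgrad}, (C1) and the compactness of $S$. By Lemma \ref{Lconv}, $\zeta=0$ is the only small critical point on $\cP^\perp$, and $W_L(AF_\zeta)>W_L(AF)$ for small $\zeta\ne0$. The first fact gives the second assertion, since variations in $\cP^\perp$ preserve volume. The second fact and (C2) give strict minimality.
\end{proof}

\begin{lemma}\label{Lbin}
Let $m_1,m_2>0$. For every large $L_0$ there is a figure of equilibrium with two nearly spherical components of volumes $m_1,m_2$ that satisfies (H1)--(H3) and is a strict minimizer.
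\end{lemma}

\begin{proof}
Let $B_i$ be the centered ball of volume $m_i$ and radius $\varrho_i$, and define $\ell$ by $L_0^2=\ell\,m_1^2m_2^2/(m_1+m_2)$. As in the previous proof, a domain close to a translate of $B_i$ and of the same volume is a translate of $(B_i)_{\zeta_i}$, with $\zeta_i$ orthogonal to the affine functions. Up to translation it therefore suffices to consider
\[
\Omega=\big(\ell r+(B_1)_{\zeta_1}\big)\cup(B_2)_{\zeta_2},
\]
with $r\in\R^3$ near the horizontal unit circle. Expanding $I(\Omega)$ and the interaction energy in $1/\ell$, we get
\[
W_{L_0}(\Omega)=W^{\rm self}(\zeta)+\ell^{-1}w(r)+\ell^{-2}\mathcal R(r,\zeta,\ell^{-1}),\qquad w(r)=m_1m_2\Big(\frac1{2|r'|^2}-\frac1{|r|}\Big).
\]
Here $W^{\rm self}$ is the sum of the gravitational energies of the two components. The remainder $\mathcal R$ and its $H^3$-valued gradient are analytic up to $\ell^{-1}=0$.

The point $\zeta=0$ is critical for $W^{\rm self}$. On spherical harmonics of degree $l\ge2$ the Hessian equals $4\pi\varrho_i(\frac13-\frac1{2l+1})$, so it is coercive in $L^2$ and invertible on $H^3$. By the implicit function theorem and Lemma \ref{Lconv}, for large $\ell$ there is a unique minimizer $\zeta(r)$ in a fixed ball, and $\zeta(r)=O(\ell^{-2})$ in $C^2$. The minimum value is invariant under the rotations $R_\vartheta$ and equals $W^{\rm self}(0)+\ell^{-1}w(r)+O(\ell^{-2})$ in $C^2$. In a meridian half-plane, $w$ has a nondegenerate minimum at $|r'|=1$, $r_3=0$. This minimum persists for large $\ell$. After a translation we obtain a set $F$ with barycenter $0$ that minimizes $W_{L_0}$ locally, and strictly modulo translations and the rotations $R_\vartheta$. In particular, $F$ is a figure of equilibrium.

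Since $\omega_0=O(\ell^{-3/2})$, (H2) holds. Each $\Gamma_i$ is a $C^{1,\alpha}$ level surface of $\Phi_{F,L_0}$, and $\nabla\Phi_{F,L_0}\neq0$ on it. If $\Gamma\in C^{k,\alpha}$, then $U_F\in C^{k+1,\alpha}(\overline F)$ by the Schauder estimates for the Newtonian potential, and hence $\Gamma\in C^{k+1,\alpha}$. This gives (H1).

Finally, suppose that an infinitesimal rotation $\xi\ne0$ about some line is tangent to both boundaries. Then $\xi\cdot\nabla U_F=0$, so the harmonic polynomial $\xi\cdot x'$ vanishes on $\Gamma$, and hence everywhere. The line is thus the $x_3$-axis. But it must contain the barycenters of both components, which is false. This gives (H3).
\end{proof}

\section{Uniform \L ojasiewicz--Simon Inequality}

Let $P_0$ subtract the mean value on each $\Gamma_i$, and write $\zeta=\mu+P_0\zeta$. The conserved quantities are encoded in $\lambda=(L,\mu)\in\R^{1+N}$, and we put $\lambda_0=(L_0,0)$. Let $K$ be the finite-dimensional kernel of $P_0D_\zeta G(0,L_0)$ in $P_0H^3(\Gamma)$, and let $\Pi$ be the orthogonal projection onto $K$. We begin with Simon's reduction \cite{Si}, carried out with parameters.

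\begin{lemma}\label{Lred}
There is an analytic function $g$ near $(0,\lambda_0)\in K\times\R^{1+N}$, with $g(0,\lambda_0)=E_*$, such that for $(\zeta,L)$ near $(0,L_0)$ and $\xi=\Pi\zeta$,
\[
|W_L(F_\zeta)-g(\xi,\lambda)|\le C\|P_0G(\zeta,L)\|_{H^3}^2,\qquad |\nabla_\xi g(\xi,\lambda)|\le C\|P_0G(\zeta,L)\|_{H^3}.
\]
\end{lemma}

\begin{proof}
The operator $P_0D_\zeta G(0,L_0)$ is symmetric and Fredholm of index zero. So it is an automorphism of the orthogonal complement $K^\perp$ of $K$ in $P_0H^3$. By the analytic implicit function theorem, the equation $(P_0-\Pi)G(\bar\zeta,L)=0$ has a unique small solution $\bar\zeta(\xi,\lambda)\in\mu+\xi+K^\perp$. Put $g=W_L(F_{\bar\zeta})$. Then $\nabla_\xi g=\Pi G(\bar\zeta,L)$.

Since $\zeta-\bar\zeta\in K^\perp$, we have $\|\zeta-\bar\zeta\|_{H^3}\le C\|P_0G(\zeta,L)\|_{H^3}$. Consequently $\|P_0G\|_{H^3}\le C\|P_0G(\zeta,L)\|_{H^3}$ on the segment from $\bar\zeta$ to $\zeta$. Both estimates follow.
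\end{proof}

The critical values of $g(\cdot,\lambda)$ may split as $\lambda$ varies, so we cannot use a single gradient inequality. We use an integrated form, proved by the argument of \cite{Ku,DK}.

\begin{lemma}\label{Lomin}
Let $h(z,\lambda)$ be analytic near $(0,\lambda_0)\in\R^k\times\R^{1+N}$. For small $R$ and $|\lambda-\lambda_0|$ put
\[
\fm(e)=\min\{|\nabla_zh(z,\lambda)|:\ |z|\le R,\ h(z,\lambda)=e\},\qquad \min\emptyset=\infty .
\]
Then $\int_\R de/\fm(e)\le CR$, where $C$ does not depend on $R$ or $\lambda$.
\end{lemma}

\begin{proof}
The restriction of $h$ to a compact box is definable in the o-minimal structure $\R_{\rm an}$; see \cite{DM}. By definable choice, the minimum is attained at a point $\gamma(e)$ that depends definably on $(e,R,\lambda)$. By cell decomposition there is a number $N_0$, independent of $(R,\lambda)$, such that the domain of $\gamma$ consists of finitely many points and of at most $N_0$ intervals on which each coordinate of $\gamma$ is $C^1$ and monotone. On these intervals $1=\nabla_zh\cdot\dot\gamma\le\fm\,|\dot\gamma|$. Hence $\int de/\fm\le\int|\dot\gamma|\,de\le2kN_0R$.
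\end{proof}

To a triple $(X,u,L)$ we associate the parameter $\lambda$ determined by $L$ and the volumes of $X(F)$, and the numbers
\[
E=W_L(X(F))+\frac12\int_F|u|^2j_X,\qquad \cY=\|u\|_{L^2(F)}+\|P(\Phi_{X(F),L}\circ X)\|_{H^3(\Gamma)} .
\]

\begin{lemma}\label{LLS}
There are $\delta_1>0$ and $\theta\in(0,\frac12]$ such that the following holds for triples with $\|X-\id\|_{H^2_*}+\|u\|_{L^2}+|L-L_0|\le\delta_1$.

\noindent (i) If $\lambda=\lambda_0$, then $|E-E_*|^{1-\theta}\le C\cY$.

\noindent (ii) For $0<\rho\le\delta_1$ and $|\lambda-\lambda_0|\le\rho$ there is a Borel function $\fm_{\rho,\lambda}:\R\to[0,\infty]$ with
\[
\int_\R\frac{de}{\fm_{\rho,\lambda}(e)}\le C\rho^{1/2},
\]
such that $\fm_{\rho,\lambda}(E)\le C\cY$ for every triple with parameter $\lambda$ that satisfies $d(X(F))\le\rho$ and $E\le E_*+\rho$.
\end{lemma}

\begin{proof}
Choose $\vartheta$ that realizes $d(X(F))$. Then $|R_\vartheta F\triangle F|\le C\delta_1$. By compactness, $R_\vartheta$ is close to a rotation that preserves $F$ if $\delta_1$ is small. After composing with the inverse of that rotation, we may assume that $\vartheta$ is small. We replace $X$ by $R_\vartheta X$, which changes neither $E$ nor $\cY$.

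The map $X|_\Gamma$ is $C^3$-close to the identity. Its composition with the nearest point projection onto $\Gamma$ is therefore a $C^3$ diffeomorphism of $\Gamma$ close to the identity. It follows that $X(F)=F_\zeta$ with $\zeta$ small in $H^3$, and that
\[
\|P_0G(\zeta,L)\|_{H^3}\le C\cY,\qquad |\xi|=|\Pi\zeta|\le C\|\zeta\|_{L^1}=C\,d(X(F)).
\]
By Lemma \ref{Lred}, $|E-g(\xi,\lambda)|\le C\cY^2$ and $|\nabla_\xi g|\le C\cY$. Define
\[
h(z,\lambda)=g(\xi,\lambda)+r^2-s^2,\qquad z=(\xi,r,s)\in K\times\R^2,
\]
and choose $r,s$ with $rs=0$ and $r^2-s^2=E-g(\xi,\lambda)$. Then $z$ is small, and
\[
h(z,\lambda)=E,\qquad |\nabla_zh(z,\lambda)|\le C\cY .
\]
Assertion (i) follows from the inequality of \L ojasiewicz \cite{Lo} for $h(\cdot,\lambda_0)$ at $z=0$.

In case (ii) we have $|\xi|\le C\rho$ and $|g-E_*|\le C\rho$. The function $W_L(\Omega)$ is Lipschitz with respect to $L$ and to the measure of the symmetric difference, so $E\ge E_*-C\rho$. Hence $r^2+s^2\le C\rho$ and $|z|\le C\rho^{1/2}$. Now apply Lemma \ref{Lomin} with $R=C\rho^{1/2}$.
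\end{proof}

\section{Linearized Problem}

The principal part of $\cL$ is
\[
\cL^0Y=\big(\cS(u,q)-(\nabla\cH\phi,0,0),\ \ \phi_t+P(a\,u\cdot n)\big).
\]
We introduce the seminorm
\[
|Y|=\|u\|_{L^2_tH^0_3}+\|u\|_{L^2_tH^{7/2}(\Gamma)}+\|\phi\|_{L^2_tH^{3/2}(\Gamma)} .
\]
Since $S$ gains one derivative,
\begin{equation}\label{lot}
\|\cL Y-\cL^0Y\|_{\FF}\le C\|\cL Y-\cL^0Y\|_{\FF_3}\le C|Y| .
\end{equation}
This seminorm is compact on $\EE$. Indeed, for $Y$ in a bounded set, $u$ is bounded in $L^2_tH^2\cap L^2_tH^1_3\cap H^1_tL^2$. By the Aubin--Lions lemma it is precompact in $L^2_tH^0_3$ and in $L^2_tH^1$. Its trace is then precompact in $L^2_tL^2(\Gamma)$ and, by \eqref{emb}, bounded in $L^2_tH^4(\Gamma)$. Finally, $\phi$ is bounded in $H^1_tH^3(\Gamma)$.

\begin{lemma}\label{Liso}
The map $Y\mapsto(\cL Y,Qu(0),\phi(0))$ is an isomorphism from $\EE$ onto $\FF\times QH^1_*\times PB^3$. If $Qu(0)=0$, $\phi(0)=0$ and $\cL Y=0$ on $(0,\tau)$, then $Y=0$ on $(0,\tau)$.
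\end{lemma}

\begin{proof}
Replace $\cL$ by $\cL^0$, and in $\cL^0$ replace $\nabla\cH\phi$ by $\nabla\cH\phi(0)$. The resulting map is invertible: one applies Lemma \ref{Lstokes} and then integrates the equation for $\phi$. Both replacements are compact perturbations. For the first one this is \eqref{lot}. For the second, $\phi-\phi(0)$ is bounded in $H^1_tH^4(\Gamma)$, hence precompact in $L^2_tH^{7/2}(\Gamma)$, and $\nabla\cH$ maps this space to $L^2_tH^3(F)$. So our map is Fredholm of index zero, and it remains to prove the last assertion.

Under its hypotheses, $\Div u=0$ and $u(0)=0$. Multiply the first equation by $u$ and the last by $\phi/a$. The terms $\int_\Gamma\phi\,u\cdot n$ cancel. Moreover,
\[
\|S(u\cdot n)\|_{L^2(\Gamma)}\le C\|u\cdot n\|_{H^{-1/2}(\Gamma)}\le C\|u\|_{L^2(F)} .
\]
Hence $\frac{d}{dt}(\|u\|_{L^2}^2+\langle\phi,\phi\rangle)\le C(\|u\|_{L^2}^2+\langle\phi,\phi\rangle)$. Thus $u$ and $\phi$ vanish, and then so does $q$.
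\end{proof}

Next we show that there are no undamped linearized motions. This is the only place where (H3) is used.

\begin{lemma}\label{Lobs}
If $Y\in\EE_2$, $\cL Y=0$ and $\cO Y=0$, then $Y=0$. Consequently, for each $\gamma>0$ there is $C_\gamma$ such that
\begin{equation}\label{ehr}
|Y|\le\gamma\|Y\|_{\EE}+C_\gamma\big(\|\cL Y\|_{\FF}+\|\cO Y\|\big)\qquad\text{for all }Y\in\EE .
\end{equation}
\end{lemma}

\begin{proof}
Write $\omega=\omega_0$ and $\dot\omega=\dot\omega_{\id}$. Since $Du=0$, we have $u=u_i:=\alpha_i(t)+\beta_i(t)\times y$ in $F_i$, and $q=0$ on $\Gamma$. The function $\Psi=\cH\phi-q$ equals $\phi$ on $\Gamma$, and
\[
\nabla\Psi=u_t+2\omega e_3\times u+\dot\omega e_3\times y .
\]
The curl of this equation is $\dot\beta_i+\omega e_3\times\beta_i+\dot\omega e_3=0$. Inserting this, we find in $F_i$, modulo affine functions of $y$,
\begin{equation}\label{Psi}
\Psi\equiv\omega\big(y_3\,\beta_i\cdot y-(\beta_i\cdot e_3)|y|^2\big),\qquad
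\Psi_t\equiv\omega^2y'\cdot u_i+\omega\dot\omega|y'|^2 .
\end{equation}

Let $S_j$ be the single layer potential of $\Gamma_j$. For a rigid field $w$ on $\R^3$ we have $w\cdot\nabla U_{F_j}=-S_j(w\cdot n)$, because $(w(x)-w(y))\cdot(x-y)=0$. So the last equation of $\cL Y=0$ reads, on $\Gamma_i$ and up to a constant,
\[
\phi_t=h_i+\omega^2y'\cdot u_i+\omega\dot\omega|y'|^2,\qquad h_i:=\sum_{j\ne i}S_j\big((u_j-u_i)\cdot n\big).
\]
By \eqref{Psi}, $h_i$ agrees with an affine function on $\Gamma_i$, and hence in $F_i$. By (H1), the exterior of $\bigcup_{j\ne i}\overline{F_j}$ is connected. The function $h_i$ is harmonic there and decays at infinity, so it vanishes there. By continuity and the maximum principle it vanishes everywhere. The jump relation now gives $(u_j-u_i)\cdot n=0$ on $\Gamma_j$.

Exchanging $i$ and $j$, we see that the rigid field $u_i-u_j$ is tangent to both $\Gamma_i$ and $\Gamma_j$. A nonzero rigid field tangent to a compact surface generates the rotations about a line. So (H3) implies that $u=\alpha+\beta\times y$ is a single rigid field on $F$.

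We now use the remaining components of $\cO Y=0$. Let $M=\int_Fy\otimes y$. Since $\Phi_{F,L_0}$ is locally constant on $\Gamma$,
\[
0=\int_Fy\times\nabla\Phi_{F,L_0}=\omega^2\int_Fy_3\,e_3\times y ,
\]
that is, $Me_3=M_{33}e_3$. From $\int_Fu=0$ we get $\alpha=0$. Next, $\mathsf m=(\tr M)\beta-M\beta$, and $e_3\cdot\mathsf m=I(F)\beta_3$ gives $\beta_3=0$. Thus $\Psi=\omega y_3\,\beta\cdot y$ up to a locally constant function, and
\[
\int_\Gamma\phi\,y\times n\,dS=\int_Fy\times\nabla\Psi\,dy=\omega e_3\times(M_{33}\beta-M\beta).
\]
The last component of $\cO Y$ is therefore $-\omega I(F)\,e_3\times\beta$, and so $\beta=0$. Hence $u=0$. Then $\phi=P\phi$ is locally constant, so $\phi=0$, and finally $q=0$.

If \eqref{ehr} failed, there would be a bounded sequence in $\EE$ with $|Y|=1$ along which $\cL Y$ and $\cO Y$ tend to $0$. A subsequence would converge weakly in the Hilbert space $\EE_2$ and strongly in $|\cdot|$. Its limit would contradict the first part.
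\end{proof}

The slow relaxation of the surface is described by a stationary problem. For $\phi$ on $\Gamma$ let $(V\phi,\varpi\phi)$ solve
\[
V\phi-\Div\T(V\phi,\varpi\phi)=0,\quad \Div V\phi=0\ \text{ in }F,\qquad \T(V\phi,\varpi\phi)n=\phi\,n\ \text{ on }\Gamma,
\]
and put $\Lambda\phi=a\,V\phi\cdot n$. We use elliptic regularity for this system, both with the traction condition and with the slip condition \cite{ADN,SSc}. For integers $k\ge0$ it gives a velocity in $H^{k+2}(F)$ and a pressure in $H^{k+1}(F)$ in each of two cases. In the first, the traction is prescribed in $H^{k+1/2}(\Gamma)$. In the second, the tangential traction vanishes, and the normal velocity is prescribed in $H^{k+3/2}(\Gamma)$ with zero flux through each $\Gamma_i$.

\begin{lemma}\label{Lspec}
The operator $\Lambda$ is bounded, self-adjoint and positive on $(\mathring H^0,\langle\cdot,\cdot\rangle)$. Let $\Delta_j$, $j\ge0$, be its spectral projection for the interval $(2^{-j-1}\|\Lambda\|,2^{-j}\|\Lambda\|]$. Then, for $\phi=P\phi$ and $\psi\in\mathbb K$,
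\[
\|\phi\|_{B^s}\simeq\sum_j2^{sj}\|\Delta_j\phi\|_{L^2}\quad(s=3,4),\qquad
\|\psi\|_{\mathbb K}\simeq\sum_j2^{4j}\|\Delta_j\psi\|_{L^2_tL^2}.
\]
\end{lemma}

\begin{proof}
For every divergence free $w\in H^1(F)$,
\[
\int_F\big(V\phi\cdot w+2\nu DV\phi:Dw\big)dy=\int_\Gamma\phi\,w\cdot n\,dS .
\]
Taking $w=V\tilde\phi$ shows that $\Lambda$ is symmetric and nonnegative. The flux of $V\phi$ through each $\Gamma_i$ vanishes, so $P\Lambda=\Lambda$. The traces $w\cdot n$ fill the space of $H^{1/2}$ functions with zero mean on each $\Gamma_i$. With Korn's inequality this gives $\langle\Lambda\phi,\phi\rangle\simeq\|\phi\|_{H^{-1/2}}^2$ on $\mathring H^0$. By duality, the domain of $\Lambda^{-1/2}$ is $\mathring H^{1/2}$.

By the regularity theory just quoted, $\Lambda:\mathring H^{k+1/2}\to\mathring H^{k+3/2}$ is an isomorphism; its inverse is obtained from the slip problem. Hence the domain of $\Lambda^{-s}$ is $\mathring H^s$ for $s=\frac12,\frac32,\dots$, and $\|\phi\|^2_{H^s}\simeq\sum_j4^{sj}\|\Delta_j\phi\|_{L^2}^2$ for these $s$. The lemma follows by real interpolation of weighted sequence spaces \cite[Theorem 5.6.1]{BL}.
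\end{proof}

We come to the main linear estimate.

\begin{lemma}\label{Lsum}
Let $T\in\mathbb N$ and let $Y=(u,q,\phi)$ be defined on $(0,T)$, with $u,\phi$ continuous in time and $Y_k\in\EE$. Then, with $C$ independent of $T$,
\[
\sum_{k<T}\|Y_k\|_{\EE}\le C\Big(\|u(0)\|_{H^1_*}+\|\phi(0)\|_{B^4}+\sum_{k<T}\big(\|\cL Y_k\|_{\FF}+\|\cO Y_k\|\big)\Big).
\]
\end{lemma}

\begin{proof}
Write $\cL^0Y=((f,g,h),\psi)$, and put
\[
r_k=\|\cL Y_k\|_{\FF}+|Y_k|,\qquad \mathcal D=\|u(0)\|_{H^1_*}+\|\phi(0)\|_{B^4}+\sum_{k<T}r_k .
\]
By \eqref{lot}, $\|\cL^0Y_k\|_{\FF}\le Cr_k$.

\emph{Step 1: the fast part.} Let $\hat u=u-V\phi$ and $\hat q=q-\varpi\phi-\cH\phi$. Then
\[
\cS(\hat u,\hat q)=\big(f+V\phi-V\phi_t,\ g,\ h\big).
\]
The operator $V$ maps $H^{3/2}(\Gamma)$ to $H^3(F)\subset H^0_3$, and $\phi_t=\psi-P(a\,u\cdot n)$. Therefore
\[
\|\cS(\hat u_k,\hat q_k)\|_{\mathbb D}+\|\hat u_k\|_{L^2_tH^0_3}\le Cr_k .
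\]
The pair $(t\hat u_k,t\hat q_k)$ vanishes at $t=0$, and $\cS(t\hat u_k,t\hat q_k)=t\,\cS(\hat u_k,\hat q_k)+(\hat u_k,0,0)$. So Lemma \ref{Lstokes} gives $\|\hat u(k+1)\|_{H^1_*}\le Cr_k$. Also $\|\hat u(0)\|_{H^1_*}\le C\mathcal D$. We apply Lemma \ref{Lstokes} once more, now to $(\hat u_k,\hat q_k)$, and sum over $k$. This yields
\begin{equation}\label{fast}
\sum_{k<T}\|(\hat u_k,\hat q_k)\|_{\mathbb U_*\times\mathbb Q_*}\le C\mathcal D .
\end{equation}

\emph{Step 2: the slow part.} The function $\phi$ solves
\[
\phi_t+\Lambda\phi=\hat\psi:=\psi-P(a\,\hat u\cdot n),
\]
and $\sum_k\|\hat\psi_k\|_{\mathbb K}\le C\mathcal D$ by \eqref{fast}. On the range of $\Delta_j$ the semigroup $e^{-t\Lambda}$ has norm at most $e^{-c2^{-j}t}$. Duhamel's formula then gives
\[
\sum_{k<T}\ \sup_{k\le t\le k+1}\|\Delta_j\phi(t)\|_{L^2}\le C2^j\Big(\|\Delta_j\phi(0)\|_{L^2}+\sum_{k<T}\|\Delta_j\hat\psi_k\|_{L^2_tL^2}\Big).
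\]
Multiply by $2^{3j}$ and sum over $j$. By Lemma \ref{Lspec}, the right side is then at most $C\mathcal D$, and the left side controls $\sum_k(\|\phi(k)\|_{B^3}+\|\Lambda\phi_k\|_{\mathbb K})$. With the equation for $\phi_t$ we obtain
\begin{equation}\label{slow}
\sum_{k<T}\|\phi_k\|_{\mathbb S}\le C\mathcal D .
\end{equation}

\emph{Step 3: conclusion.} Since $\mathbb S_m\subset H^1_tH^{m+1/2}(\Gamma)$, the map $\phi\mapsto(V\phi,\varpi\phi+\cH\phi)$ is bounded from $\mathbb S_m$ to $\mathbb U_m\times\mathbb Q_m$. So \eqref{fast} and \eqref{slow} give $\sum_k\|Y_k\|_{\EE}\le C\mathcal D$. We estimate the terms $|Y_k|$ in $\mathcal D$ by \eqref{ehr} with a small $\gamma$, and absorb $\gamma\sum_k\|Y_k\|_{\EE}$ in the left side.
\end{proof}

\section{Convergence to Equilibrium and Stability}

For a solution put
\[
\eps(t)=\|X(t)-\id\|_{H^2_*}+\|u(t)\|_{H^1_*}+|L-L_0| .
\]
Then $\eps(0)\le C\eps$. Conversely, the state at time $t$, seen in the rotating frame, constitutes data of size at most $C\eps(t)$.

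\medskip
\noindent\textbf{Part I. Existence and a Priori Estimate}

\begin{lemma}\label{Lloc}
If $\eps(0)$ is small, there is a unique solution on $[0,1]$, and
\[
\|Y\|_{\EE}+\|X-\id\|_{\XX}\le C\eps(0).
\]
\end{lemma}

\begin{proof}
Let $u_0,\phi_0$ be the initial values in \eqref{init}. Given $Y\in\EE$, put $X=X_0+\int_0^tu$. By Lemma \ref{Liso} we can define $\tilde Y$ by
\[
\cL\tilde Y=(\cL-\cL_X)Y,\qquad Q\tilde u(0)=Qu_0,\qquad \tilde\phi(0)=\phi_0 .
\]
By Lemma \ref{Lform}(i), the map $Y\mapsto\tilde Y$ is a contraction of a ball of radius $C\eps(0)$. Its fixed point solves \eqref{sys}. The field $w=u(0)-u_0$ satisfies $Qw=0$ and $\Div((\adj\nabla X_0)w)=0$. Thus $w=\nabla\Delta_D^{-1}\Div((\mathrm{Id}-\adj\nabla X_0)w)$. This forces $w=0$, because $\mathrm{Id}-\adj\nabla X_0$ is uniformly small.

Let $(\bar X,\bar Y)$ be any other solution with the same data. Let $X^\tau,\bar X^\tau$ be the two maps frozen after time $\tau$. By \eqref{star} and dominated convergence, both tend to $X_0$ in $\XX$ as $\tau\to0$. On $(0,\tau)$,
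\[
\cL(Y-\bar Y)=(\cL-\cL_{\bar X^\tau})(Y-\bar Y)+(\cL_{\bar X^\tau}-\cL_{X^\tau})Y .
\]
Let $\|\cdot\|_\tau$ be the quotient norm on restrictions of $\EE$ to $(0,\tau)$. Then $\|X^\tau-\bar X^\tau\|_{\XX}\le C\|Y-\bar Y\|_\tau$. For small $\tau$, Lemmas \ref{Lform}(i) and \ref{Liso} give $\|Y-\bar Y\|_\tau\le\frac12\|Y-\bar Y\|_\tau$, so the solutions agree on $(0,\tau)$. Since $\eps(t)$ stays small, this argument can be restarted at any time up to which they agree.
\end{proof}

Let $\cY(t)$ be the quantity of Section 4 along a solution. By \eqref{ids} and \eqref{emb},
\begin{equation}\label{Ybound}
\sup_{k\le t\le k+1}\cY(t)\le C\|Y_k\|_{\EE}.
\end{equation}

\begin{lemma}\label{Lapriori}
There is $\delta>0$ with the following property. Let $T\in\mathbb N$, and suppose that a solution on $[0,T]$ satisfies
\begin{equation}\label{boot}
\|X_{(k)}-\id\|_{\XX}+\|Y_k\|_{\EE}+|L-L_0|\le\delta\qquad\text{for all }k<T.
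\end{equation}
Then Lemma \ref{LLS} applies at every time $t\le T$, and
\begin{equation}\label{main}
\mathcal N(T)+\sum_{k<T}\|Y_k\|_{\EE}\le C(\eps+\Xi),\qquad \Xi:=\int_0^T\frac{-\dot E(t)}{\cY(t)}\,dt .
\end{equation}
Here $C$ does not depend on $T$, and the integrand is $0$ where $\dot E=0$.
\end{lemma}

\begin{proof}
The first claim holds if $\delta$ is small compared with $\delta_1$. Let $\Sigma=\sum_{k<T}\|Y_k\|_{\EE}$. By Lemma \ref{Lform} and \eqref{energy},
\[
\|\cL Y_k\|_{\FF}\le C\delta\|Y_k\|_{\EE},\qquad \|\cO Y_k\|\le C\delta\|Y_k\|_{\EE}+C\big(E(k)-E(k+1)\big)^{1/2}.
\]
For small $\delta$, Lemma \ref{Lsum} therefore gives
\[
\Sigma\le C\eps+C\sum_{k<T}\big(E(k)-E(k+1)\big)^{1/2}.
\]
By \eqref{Ybound},
\[
E(k)-E(k+1)\le C\|Y_k\|_{\EE}\int_k^{k+1}\frac{-\dot E}{\cY}\,dt .
\]
The Cauchy--Schwarz inequality now yields $\Sigma\le C\eps+C\Sigma^{1/2}\Xi^{1/2}$, and so $\Sigma\le C(\eps+\Xi)$. Finally, $\mathcal N(T)\le C(\eps+\Sigma)$ by \eqref{emb}.
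\end{proof}

\noindent\textbf{Part II. Convergence to Equilibrium}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that the solution has been constructed on $[0,T]$ for an integer $T\ge0$, that \eqref{boot} holds, and that $d(\Omega(t))\le\rho$ for $t<T$. We have $|\lambda-\lambda_0|\le C\rho$ and $E(t)\le E(0)\le E_*+C\rho$. Apply Lemma \ref{LLS}(ii) with $C\rho$ in place of $\rho$. Since $E$ is absolutely continuous and nonincreasing, a change of variables gives
\[
\Xi\le C\int_{E(T)}^{E(0)}\frac{de}{\fm_{C\rho,\lambda}(e)}\le C\rho^{1/2}.
\]
By \eqref{main}, $\mathcal N(T)+\sum_{k<T}\|Y_k\|_{\EE}\le C\rho^{1/2}$, and so $\eps(T)\le C\rho^{1/2}$. Lemma \ref{Lloc} extends the solution to $[0,T+1]$, and on the new interval the left side of \eqref{boot} is at most $C\rho^{1/2}$. None of these constants depends on $T$. So if $\rho_0$ is small, \eqref{boot} holds on $[0,T+1]$, and $\mathcal N(T+1)\le C\rho^{1/2}$.

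If $d(\Omega(t))>\rho$ at some time in the new interval, we stop, and (a) holds. Otherwise we repeat the step. If we never stop, the solution is global and $\sum_k\|Y_k\|_{\EE}<\infty$. By \eqref{emb}, $X(t)$ then converges in $H^2_*$ to some $X_\infty$, $u(t)\to0$ in $H^1_*$, and
\begin{equation}\label{Yzero}
\cY(t)\to0 .
\end{equation}
Passing to the limit in \eqref{ids}, we get $P(\Phi_{F_\infty,L}\circ X_\infty)=0$. So $F_\infty$ is a figure of equilibrium, and (b) holds.
\end{proof}

\noindent\textbf{Part III. The Energy Criterion and Its Applications}

\begin{proof}[Proof of Theorem \ref{T2}]
(i) Fix a small $\rho\le\rho_0$, and apply Theorem \ref{T1} to constrained data with $\eps\le\rho$. The state at each time constitutes constrained data of size at most $C\rho^{1/2}$. Hence $E(t)\ge E_*$ if $\rho$ is small enough. By Lemma \ref{LLS}(i),
\[
\Xi\le C\int_{E_*}^{E(0)}(e-E_*)^{\theta-1}de\le C\eps^\theta
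\]
on every finite part of the interval given by Theorem \ref{T1}. So \eqref{main} gives $\mathcal N(T)\le C\eps^\theta$, and in particular $d(\Omega(t))\le C\eps^\theta$. For small $\eps$ this excludes alternative (a).

(ii) There are constrained data of arbitrarily small size with $E(0)<E_*$. Apply Theorem \ref{T1} with $\rho=\rho_0$. In case (b), Lemma \ref{LLS}(i) and \eqref{Yzero} would give $E(t)\to E_*$. This is impossible, because $E$ is nonincreasing. So (a) holds.

(iii) Let $\rho$ be small. Suppose that (a) holds for a sequence of data whose sizes tend to $0$. At suitable times we then obtain domains $F_{\zeta_l}$ with barycenter $0$ such that
\[
\|\zeta_l\|_{H^3}\le C\rho^{1/2},\qquad d(F_{\zeta_l})>\rho,\qquad W_{L_l}(F_{\zeta_l})\le E_l(0)\to E_* .
\]
Moreover, $L_l\to L_0$, and the volumes of the components tend to $|F_i|$. A subsequence of $\zeta_l$ converges weakly in $H^3$, and uniformly, to some $\zeta$. The domain $F_\zeta$ has barycenter $0$ and the same volumes as $F$. It satisfies $W_{L_0}(F_\zeta)\le E_*$ and $d(F_\zeta)\ge\rho$. Since $\|\zeta\|_{H^3}\le C\rho^{1/2}$, this contradicts strict minimality.
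\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The spheroid $\mathcal M_{L_*}$ satisfies (H1)--(H3), and it is a strict minimizer by Lemma \ref{Lmac}. Theorem \ref{T2}(iii) gives global existence, the smallness of $\mathcal N(\infty)$, and convergence to a figure $F_\infty$ whose boundary is $C^3$-close to $\Gamma$. By Lemma \ref{Lmac} and (C2), $F_\infty$ is $\mathcal M_L$ or, if $L>L_*$, a rotated copy of $\mathcal J_L$. Since $W_L(F_\infty)=\lim_{t\to\infty}E(t)\le E(0)$, the spheroid is excluded when $E(0)<W_L(\mathcal M_L)$.

Finally, let $L>L_*$. By (C2) there are centered ellipsoids $\Omega_0$ of the same volume, with a vertical principal axis and arbitrarily close to $\mathcal M_L$, such that $W_L(\Omega_0)<W_L(\mathcal M_L)$. The field $v_0=(L/I(\Omega_0))\,e_3\times x$ satisfies \eqref{norm} and has energy $W_L(\Omega_0)$. These data have small size when $L$ is close to $L_*$.
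\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Apply Theorem \ref{T2}(iii) to the figure of Lemma \ref{Lbin}. In the limit, both components take part in one and the same rigid rotation.
\end{proof}

\begin{remark}
All results hold for every $\nu>0$, but the admissible size of the data depends on $\nu$. Theorem \ref{T3} concerns angular momenta near $L_*$. It does not determine the fate of much flatter spheroids, whose perturbations may leave the neighborhood in which Theorem \ref{T1} applies.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{AK} P.-A. Absil and K. Kurdyka, On the stable equilibrium points of gradient systems, \emph{Systems Control Lett.} 55 (2006), 573--577.

\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, \emph{Comm. Pure Appl. Math.} 17 (1964), 35--92.

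\bibitem{AB} H. Attouch and J. Bolte, On the convergence of the proximal algorithm for nonsmooth functions involving analytic features, \emph{Math. Program.} 116 (2009), 5--16.

\bibitem{BH} D. Bambusi and E. Haus, Asymptotic stability of synchronous orbits for a gravitating viscoelastic sphere, \emph{Celestial Mech. Dynam. Astronom.} 114 (2012), 255--277.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation Spaces}, Springer, 1976.

\bibitem{Ch} S. Chandrasekhar, \emph{Ellipsoidal Figures of Equilibrium}, Yale University Press, 1969.

\bibitem{CLW} M. Cheng, Z. Lin and Y. Wang, Global stability and sharp energy decay for slowly rotating viscous stars, arXiv:2612.37244.

\bibitem{DK} D. D'Acunto and K. Kurdyka, Bounding the length of gradient trajectories, \emph{Ann. Polon. Math.} 127 (2021), 13--50.

\bibitem{DHMT} R. Danchin, M. Hieber, P. B. Mucha and P. Tolksdorf, Free boundary problems via Da Prato--Grisvard theory, arXiv:2011.07918.

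\bibitem{DM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, \emph{Duke Math. J.} 84 (1996), 497--540.

\bibitem{GT} Y. Guo and I. Tice, Almost exponential decay of periodic viscous surface waves without surface tension, \emph{Arch. Ration. Mech. Anal.} 207 (2013), 459--531.

\bibitem{Hut} P. Hut, Stability of tidal equilibrium, \emph{Astron. Astrophys.} 92 (1980), 167--170.

\bibitem{Ku} K. Kurdyka, On gradients of functions definable in o-minimal structures, \emph{Ann. Inst. Fourier} 48 (1998), 769--783.

\bibitem{Lo} S. \L ojasiewicz, \emph{Ensembles semi-analytiques}, I.H.\'E.S. notes, 1965.

\bibitem{Lia} A. M. Lyapunov, Sur la stabilit\'e des figures ellipso\"idales d'\'equilibre d'un liquide anim\'e d'un mouvement de rotation, \emph{Ann. Fac. Sci. Toulouse} (2) 6 (1904), 5--116 (Russian original 1884).

\bibitem{Ly} R. A. Lyttleton, \emph{The Stability of Rotating Liquid Masses}, Cambridge University Press, 1953.

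\bibitem{Po} H. Poincar\'e, Sur l'\'equilibre d'une masse fluide anim\'ee d'un mouvement de rotation, \emph{Acta Math.} 7 (1885), 259--380.

\bibitem{PT} W. H. Press and S. A. Teukolsky, On the evolution of the secularly unstable, viscous Maclaurin spheroids, \emph{Astrophys. J.} 181 (1973), 513--517.

\bibitem{PS} J. Pr\"uss and G. Simonett, \emph{Moving Interfaces and Quasilinear Parabolic Evolution Equations}, Birkh\"auser, 2016.

\bibitem{RS} P. H. Roberts and K. Stewartson, On the stability of a Maclaurin spheroid of small viscosity, \emph{Astrophys. J.} 137 (1963), 777--790.

\bibitem{SS} Y. Shibata and S. Shimizu, On the $L_p$-$L_q$ maximal regularity of the Neumann problem for the Stokes equations in a bounded domain, \emph{J. Reine Angew. Math.} 615 (2008), 157--209.

\bibitem{Si} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983), 525--571.

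\bibitem{So1} V. A. Solonnikov, On the stability of non-symmetric equilibrium figures of a rotating viscous incompressible liquid, \emph{Interfaces Free Bound.} 6 (2004), 461--492.

\bibitem{So3} V. A. Solonnikov, On instability of axially symmetric equilibrium figures of rotating viscous incompressible liquid, \emph{J. Math. Sci.} 136 (2006), 3812--3825.

\bibitem{So2} V. A. Solonnikov, On the stability of uniformly rotating viscous incompressible self-gravitating liquid, \emph{J. Math. Sci.} 152 (2008), 713--740.

\bibitem{So4} V. A. Solonnikov, Instability of rotating fluid, \emph{J. Math. Sci.} 166 (2010), 91--105.

\bibitem{SSc} V. A. Solonnikov and V. E. \v S\v cadilov, On a boundary value problem for a stationary system of Navier--Stokes equations, \emph{Proc. Steklov Inst. Math.} 125 (1973), 186--199.

\bibitem{TT} W. Thomson and P. G. Tait, \emph{Treatise on Natural Philosophy}, 2nd ed., Part II, Cambridge University Press, 1883, \S778$''$.

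\end{thebibliography}

\end{document}
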